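\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,amscd,hyperref}

\newcommand{\rr}{\mathbb{R}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\sph}{\mathbb{S}}
\newcommand{\CP}{\mathbb{C}P}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\Wh}{\mathrm{Wh}}
\newcommand{\dfn}[1]{\textbf{#1}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem*{ques}{Question}
\numberwithin{equation}{section}

\begin{document}

\title[Legendrian Spheres of Finite Order]{Legendrian Spheres of Finite Order:
Generating Families and Fillings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In infinitely many dimensions, the standard contact $\rr^{2n+1}$ contains a
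Legendrian sphere that has no exact Lagrangian filling and no
linear-at-infinity generating family, although its microlocal sheaf category
is that of the unknot, even over the sphere spectrum. The sphere has finite
order: a connected sum of copies of it is the standard unknot. The obstruction
is an odd torsion class in the algebraic $K$-theory of spaces.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Lagrangian fillings, generating families and sheaves are closely related
structures on a Legendrian submanifold. A filling with trivial stable Gauss map
gives a linear-at-infinity generating family \cite{Li}, and the sublevel sets
of a generating family give a sheaf. Bourgeois, Sabloff and Traynor \cite{BST}
built fillings and generating families by isotopy, spinning and handle
attachment, and used them to decide which values of the invariants occur. This
paper concerns the converse problem of whether the invariants can certify that
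a given Legendrian has these structures.

\subsection{Results}

A strong test is to assume that the whole category of sheaves with singular
support in the Legendrian is as simple as possible. Over $\zz$, this category
encodes the partially wrapped Fukaya category \cite{GPS}. Over the sphere
spectrum, it carries stable homotopy information as well.

\begin{ques}[Existence]
Suppose that a Legendrian sphere in $\rr^{2n+1}=J^1\rr^n$ has the sheaf
category of the unknot for all coefficients. Must it have a linear-at-infinity
generating family? Must it be fillable?
\end{ques}

A second question involves no invariants. For $n=1$ its answer is negative,
since the knot genus and $tb+1$ are additive.

\begin{ques}[Inverses]
Can a nontrivial Legendrian sphere be a connected summand of the standard
unknot?
\end{ques}

One example answers both questions.

\begin{thm}\label{thm:main}
Let $p$ be a sufficiently large prime and let $n=2p^2+2p-5$. There is a
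Legendrian submanifold $\Lambda\subset\rr^{2n+1}$, diffeomorphic to $S^n$,
with the following properties.
\begin{enumerate}
\item For some $r\geq2$, the connected sum of $r$ copies of $\Lambda$ is
Legendrian isotopic to the standard unknot.
\item Let $R$ be any commutative ring spectrum. Taking the microstalk at a
point of $\Lambda$ is an equivalence from the category of compactly supported
sheaves of $R$-modules on $\rr^n\times\rr$ with singular support in $\Lambda$
to the category of $R$-modules, just as for the unknot.
\item $\Lambda$ has no linear-at-infinity generating family.
\item $\Lambda$ has no exact Lagrangian filling.
\end{enumerate}
\end{thm}

Part (4) makes no assumption on the orientability or the Maslov class of the
filling. It follows that sheaves over the sphere spectrum detect neither the
unknot nor fillability. It also follows that a connected sum can bound a
Lagrangian disk when none of its summands is fillable. The method needs high
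dimensions, and it says nothing about the conjectural characterization of
fillable classical knots in \cite{HS}.

\subsection{Earlier Work and Method}

Pseudoisotopy theory entered the study of generating families with Eliashberg
and Gromov \cite{EG}. Waldhausen's space of tubes \cite{Wa} was used by Kragh
\cite{Kr2} and by Abouzaid, Courte, Guillermou and Kragh \cite{ACGK}.
\'Alvarez-Gavela and Igusa \cite{AGI} used torsion to distinguish Legendrians
over closed surfaces that have the same ordinary sheaf invariants. With
Sullivan \cite{AGIS}, they found Legendrians over closed manifolds with
nontrivial tube torsion. Courte and Shende \cite{CS} have given a topological
classification of generating functions in terms of sheaves of spectra; we do
not use it.

The closest construction is OpenAI's counterexample to the nearby Lagrangian
conjecture in $T^*(S^9\times S^{N-1})$ \cite{OAI}. As we recall it, that
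construction couples a family of homogeneous tube functions on $\rr^N$ to the
factor $S^{N-1}$. Lemma~\ref{lem:slice} is a Legendrian version of this idea,
and we claim no originality for it. We also recall unpublished work of
Eliashberg and Kragh that detects families of unknots by $h$-cobordisms.

These examples rely on the topology of a base or of a parameter space. To work
in $J^1\rr^n$, we replace $S^{N-1}$ by a framed submanifold $X\subset\rr^n$
and use the normal directions of $X$ as parameters. The invariant then becomes
the product of a class of $h$-cobordisms with the framed bordism class of $X$.
Thus $X$ must fiber over a large sphere, so that the Legendrian is embedded,
and must be essential in framed bordism, so that the invariant survives. An
exotic sphere representing $\beta_1$ provides such an $X$, and the cyclotomic
trace detects the product.

\subsection*{Plan of the Paper}

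Section~\ref{sec:background} collects known results on generating families and
tubes. Section~\ref{sec:construction} constructs $\Lambda$ and proves parts (1)
and (2) of Theorem~\ref{thm:main}. Section~\ref{sec:invariant} defines and
computes the obstruction, and Section~\ref{sec:applications} deduces parts (3)
and (4). The homotopy theory is done in the appendix.

\section{Background Notions}\label{sec:background}

\subsection{Generating Families}\label{ssec:gf}

Let $B$ be $\rr^n$ or a compact manifold, possibly with corners. A function
$f:B\times\rr^m\to\rr$ \dfn{generates} a Legendrian $L\subset J^1B$ if $0$ is
a regular value of $\partial_\eta f$ and the map
$(x,\eta)\mapsto(x,\partial_xf,f)$ is a diffeomorphism from
$\Sigma_f=\{\partial_\eta f=0\}$ to $L$. It is \dfn{linear-at-infinity} if it
equals a nonzero linear function $A(\eta)$ outside a compact set. A
\dfn{stabilization} adds a nondegenerate quadratic form in new variables. As
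usual, we make the result linear-at-infinity again \cite[Lemma 3.8]{ST}.

A \dfn{truncated generating family} for $L$ is a pair $(f,c)$. Here $f$ is
linear-at-infinity, $c(x)$ is a regular value of $f_x=f(x,\cdot)$ depending
smoothly on $x$, and the part of $\Sigma_f$ below $c$ generates $L$. Nothing is
required of the critical points above $c$. A \dfn{germ} for $L$ is a generating
family defined only near its fiber critical set.

We write $\cG(L)$ and $\cG^\loc(L)$ for the spaces of truncated generating
families and of germs. All spaces of functions are defined by smooth families,
and we pass to the colimit under stabilization by both $+t^2$ and $-t^2$.
Restriction gives the \dfn{germ map} $\cG(L)\to\cG^\loc(L)$. We use three known
facts.

\begin{description}
\item[(G1)] Two germs for $L$ have a difference class in $[L,\zz\times BO]$,
and they are stably homotopic if it vanishes \cite{La}; see also
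\cite[Section 2.1]{Li}. So if $L$ is contractible, any two germs are homotopic
after suitable stabilizations.

\item[(G2)] Let $X$ be closed and let $I=[0,1]$. Let $L_{b,t}\subset J^1X$ be
a smooth family of closed embedded Legendrians, with $b\in I^k$ and $t\in I$.
Let $L_t\subset J^1(X\times I^k)$ be the Legendrian whose slices are the
$L_{b,t}$. Then there are weak equivalences $\cG(L_0)\simeq\cG(L_1)$ and
$\cG^\loc(L_0)\simeq\cG^\loc(L_1)$, compatible with the germ maps.

\item[(G3)] Let $M$ be closed. If a closed Legendrian in $J^1M$ has an exact
Lagrangian filling whose stable Gauss map to $U/O$ is null-homotopic, then it
has a linear-at-infinity generating family \cite{Li}.
\end{description}

Fact (G2) is the homotopy lifting property with parameters
\cite{Ch,EG,ACGK}. Indeed, extend the isotopies to compactly supported contact
isotopies, and push $c$ and the critical values beyond it above their support.
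The composition formula then transports truncated families, smoothly in all
parameters. The germ of its output depends only on the germ of its input.
Transport along the reversed isotopies is a homotopy inverse, because an
isotopy followed by its reverse contracts canonically.

In (G3), the linear function at infinity is allowed in \cite{Li} to depend on
$x$. After stabilizing, a fiberwise linear change of coordinates makes it
constant.

\subsection{Tubes and $h$-Cobordisms}

Let $H(D^m)$ be the space of $h$-cobordisms on $D^m$. We realize them as
codimension zero submanifolds of $D^m\times I$ that contain $D^m\times0$ and
are standard near the sides. Its stabilization is the infinite loop space
$\cH\simeq\Omega^{\infty+1}\Wh$, where $K(\sph)\simeq\sph\vee\Wh$ \cite{WJR}.
The map $\pi_kH(D^m)\to\pi_k\cH$ is an isomorphism for $m\geq3k+7$. The two
stabilization maps, given by the products with $I$ and with $(I,\partial I)$,
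agree up to sign on these groups \cite{Ig}.

A \dfn{tube} in $\rr^m$ is the image, under a compactly supported isotopy, of
a half-space with one trivial handle attached. Let $\cT$ be the stable space of
tubes. When tubes are sublevel sets of linear-at-infinity functions, their
stabilizations correspond to those of the functions \cite{ACGK,Kr2}. Attaching
a standard handle in the direction of a linear subspace gives the \dfn{rigid
tube map} $BO\to\cT$. Attaching an $h$-cobordism to a disk in the boundary of
the standard tube gives a map $\cH\to\cT$.

\begin{thm}[Waldhausen {\cite[Section 3]{Wa}}]\label{thm:waldhausen}
These maps fit into a map of homotopy fiber sequences
\[
\begin{CD}
G/O @>>> BO @>>> BG\\
@VVV @VVV @|\\
\cH @>>> \cT @>>> BG.
\end{CD}
\]
In particular, a class in $\pi_n\cH$ maps to zero in $\pi_n(\cT,BO)$ only if it
comes from $\pi_n(G/O)$.
\end{thm}

\section{Constructions}\label{sec:construction}

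For a prime $p$, set
\[
k=4p-3,\qquad j=2p^2-2p-2,\qquad n=j+k,\qquad N=12p.
\]
The topological input is the following statement, proved in
Appendix~\ref{sec:input}. We write $\pi^s_*$ for the stable homotopy groups of
spheres.

\begin{prop}\label{prop:input}
Let $p$ be sufficiently large.
\begin{enumerate}
\item The groups $\pi_k^s$ and $\pi_n(G/O)$ are finite of order prime to $p$.
\item There are a class $h\in\pi_k\cH$ of $p$-power order, a closed framed
submanifold $X^j\subset\rr^{n-1}$, and a submersion $v:X\to S^{N-1}$ such that
\[
h\circ\sigma\neq0\quad\text{in }\pi_n\cH.
\]
Here $\sigma:S^n\to S^k$ is the Pontryagin--Thom map of
$X\subset\rr^{n-1}\subset\rr^n$.
\end{enumerate}
\end{prop}

\subsection{Legendrians from Homogeneous Functions}

Let $\cQ$ be the space of functions $q:\rr^N\to\rr$ that are positively
homogeneous of degree two, and are smooth without critical points away from the
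origin. By Euler's identity $\langle\nabla q(w),w\rangle=2q(w)$, the last
condition says that $0$ is a regular value of $q|_{S^{N-1}}$. Fix an indefinite
nondegenerate quadratic form $Q\in\cQ$. For $u\in\rr^N$, define $w_u$ by
$\nabla Q(w_u)=u$.

Given a compact family in $\cQ$, put $\tilde q=Q+\chi(|w|)(q-Q)$, where $\chi$
vanishes near $0$ and equals $1$ outside a small ball. If the ball is small
enough, then $|\nabla\tilde q|<1$ and $|\nabla q|<1$ on it. For $\xi\in X$ and
$u=v(\xi)$, define
\begin{equation}\label{eq:G}
G_q(\xi,w)=\tilde q(w+w_u)-\langle u,w+w_u\rangle+Q(w_u).
\end{equation}
Note that $G_Q(\xi,w)=Q(w)$.

\begin{lem}\label{lem:slice}
The function $G_q$ generates a closed embedded Legendrian $L_q\subset J^1X$,
and $L_Q$ is the zero section. As a manifold, $L_q$ is the pullback of the
bundle $v:X\to S^{N-1}$ along the map
$\gamma_q=\nabla q/|\nabla q|:S^{N-1}\to S^{N-1}$.
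\end{lem}

\begin{proof}
In the coordinate $w'=w+w_u$, the fiber critical set is given by
$\nabla q(w')-v(\xi)=0$. The derivative of the left side along the Euler vector
field in $w'$ is $u$. Its derivatives in $\xi$ span $u^\perp$, since $v$ is a
submersion. Hence the equation is cut out transversely. Each ray meets the
hypersurface $\{|\nabla q|=1\}$ once, which identifies the critical set with
the stated pullback.

Euler's identity shows that the point of $J^1X$ determined by a critical point
$(\xi,w)$ has cotangent and height coordinates
\[
y=-\langle dv,w\rangle,\qquad z=-\tfrac12\langle u,w\rangle.
\]
Since $dv$ maps onto $u^\perp$, the triple $(\xi,y,z)$ determines $w$. Thus the
Legendrian immersion is injective.
\end{proof}

\subsection{The Sphere $\Lambda$}

Let $R_Q=\{Q\leq0\}\cap S^{N-1}$. Represent $h$ by a smooth family
$H_b\in H(D^{N-2})$, $b\in I^k$, that is trivial near $\partial I^k$. Insert
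$H_b$ into a collar of a disk in $\partial R_Q$. This gives regions
$R_b\subset S^{N-1}$ with $R_b=R_Q$ near $\partial I^k$. Choose $q_b\in\cQ$
with
\[
\{q_b\leq0\}\cap S^{N-1}=R_b,\qquad q_b=Q\ \text{ near }\partial I^k.
\]
The set of such choices is convex.

The family $\gamma_Q^{-1}\circ\gamma_{q_b}$ of self-maps of $S^{N-1}$ defines
an element of $\pi^s_k$ that is additive in $h$. By
Proposition~\ref{prop:input}(1), we may replace $h$ by a multiple prime to $p$
so that this element vanishes. The condition $h\circ\sigma\neq0$ is preserved.

The framing gives a tubular neighborhood $U=X\times I^k\subset\rr^n$, in which
the last coordinate of $I^k$ is the last coordinate of $\rr^n$. Define
\[
G(x,w)=\begin{cases}
G_{q_b}(\xi,w)& x=(\xi,b)\in U,\\
Q(w)& x\notin U.
\end{cases}
\]
Let $D\subset\rr^n$ be a closed ball containing $U$ in its interior. By
Lemma~\ref{lem:slice}, $G$ generates an embedded Legendrian $L\subset J^1D$.
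It equals the zero section outside $U$ and near $\partial U$.

The family $\gamma_{q_b}$ is homotopic, relative to $\partial I^k$, to the
constant family at the diffeomorphism $\gamma_Q$. Homotopic maps pull a bundle
back to isomorphic bundles. So $L|_U$ is diffeomorphic to $U$ relative to the
boundary, and $L$ is diffeomorphic to $D$ relative to the boundary.

The front of the standard unknot is a flying saucer: two sheets over a ball $E$
that meet in a cusp edge over $\partial E$. Arrange that
$D\subset\operatorname{Int}E$, that the lower sheet is $\{z=0\}$ over $D$, and
that the upper sheet lies above the front of $L$ there. Let $\Lambda$ be the
result of replacing the lower sheet over $D$ by $L$. It is an embedded
Legendrian diffeomorphic to $S^n$.

\subsection{Connected Sums}

Place $r$ copies of $\Lambda$ in a row in the last coordinate direction. Join
adjacent cusp edges by $0$-surgeries along straight segments, as in
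\cite[Section 4]{BST}. The result is the connected sum $\#^r\Lambda$.

\begin{proof}[Proof of Theorem~\ref{thm:main}(1)]
The front of $\#^r\Lambda$ is a flying saucer with $r$ translates of $L$ in its
lower sheet. Since $X\subset\rr^{n-1}$, we can slide these translates together
in the last coordinate. The result is the Legendrian associated to the $r$-fold
concatenation of the family $H_b$.

Let $r$ be the order of $h$. Since $N-2=3k+7$, this concatenation is
null-homotopic in $H(D^{N-2})$ relative to $\partial I^k$. The null-homotopy
lifts to $\cQ$. By Lemma~\ref{lem:slice}, it gives a compactly supported
Legendrian isotopy from the modified sheet to the zero section. We first raise
the upper sheet so that this isotopy stays below it.
\end{proof}

\subsection{Sheaves}

\begin{proof}[Proof of Theorem~\ref{thm:main}(2)]
For a region $V\subset D$, let $\mathcal C(V)$ be the category of sheaves on
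$V\times\rr$ that have singular support in $L|_V$ and vanish for $z\ll0$.
Restriction to a high level is a functor from $\mathcal C(V)$ to local systems
on $V$. It is an equivalence when $L|_V$ is the zero section.

It is also an equivalence for $V=U$. Indeed, the slices $L_{q_b}$ form a family
of Legendrian embeddings over a cube. So restriction from $\mathcal C(U)$ to
any one slice is an equivalence, by Guillermou--Kashiwara--Schapira \cite{GKS}
(see \cite{KL} for spectral coefficients). We may take a slice that is the zero
section.

Both categories satisfy descent for open covers. Hence $\mathcal C(D)$ is
equivalent to the category of local systems on $D$, by an equivalence that is
the standard one outside $U$. Gluing in the rest of the saucer identifies the
sheaf category of $\Lambda$ with that of the unknot, compatibly with
microstalks away from $U$. For the unknot, the microstalk is an equivalence
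with $R$-modules.
\end{proof}

\section{The Tube Invariant}\label{sec:invariant}

We now show that $L$ has only one truncated generating family up to
stabilization and homotopy, and we compute its family of sublevel sets.

\subsection{Functions with One Critical Point}

Consider pairs $(f,c)$ consisting of a linear-at-infinity function on $\rr^m$
and a regular value. Let $\cM^-$ be the stable space of pairs with exactly one
critical point below $c$, which is nondegenerate. Let $\cM^+$ be the analogous
space with exactly one critical point above $c$. The stages of these colimits
are labeled by the index and coindex of that critical point.

\begin{lem}\label{lem:morse}
The germ map from $\cM^-$ to the stable space of nondegenerate germs is a weak
equivalence. Hence the negative eigenspace gives weak equivalences
$\cM^\pm\simeq BO$. The map $\cM^-\to\cT$ that sends $(f,c)$ to $\{f\leq c\}$
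is the rigid tube map.
\end{lem}

\begin{proof}
This is standard; compare \cite{Wa,Kr2}. Consider a compact family of index
$a$. Add positive squares until $m$ is much larger than $a$ and the dimension
of the family. Choose gradient-like vector fields that are standard at
infinity, which is a contractible choice.

For large $C$, we have $\{f\leq-C\}=\{A\leq-C\}$. The descending manifold of
the critical point is then an embedded $a$-disk in the half-space
$\{A\geq-C\}$, with boundary on the bounding hyperplane. The flow deforms
$(f,c)$ to a model whose sublevel set is $\{A\leq-C\}$ together with a thin
handle along this disk. The ways of extending a function beyond its sublevel
set form a convex set.

So the fiber over a given germ is equivalent to the space of such disks with a
prescribed germ at the center. The corresponding space of maps of pairs is
contractible. By general position, the connectivity of the space of embeddings
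tends to infinity with $m-2a$. This proves the first assertion.

Nondegenerate germs retract onto the Grassmannian of their negative
eigenspaces, and the models built on standard disks are the rigid tubes. For
$\cM^+$, apply the result to $(-f,-c)$.
\end{proof}

\subsection{Uniqueness}

\begin{prop}\label{prop:unique}
Any two truncated generating families for $L\subset J^1D$ are homotopic after
suitable stabilizations.
\end{prop}

\begin{proof}
Call a Legendrian \dfn{germ-determined} if its germ map is a weak equivalence.
By Lemma~\ref{lem:morse}, the zero section over any compact base is
germ-determined. This applies to $L|_{\partial U}$ and to $L|_{U'}$, where
$U'=D\setminus\operatorname{Int}U$.

Contract $I^k$ to a boundary point. By Lemma~\ref{lem:slice}, this deforms the
family of slices $L_{q_b}$, through embedded Legendrians, to the constant
family of zero sections. By (G2), $L|_U$ is germ-determined.

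Since $L$ is the zero section near $\partial U$, a homotopy of families over
$\partial U$ can be absorbed in a collar. Therefore $\cG(L)$ is the homotopy
pullback of
\[
\cG(L|_U)\longrightarrow\cG(L|_{\partial U})\longleftarrow\cG(L|_{U'}),
\]
and the same holds for germs. Hence $L$ is germ-determined. Finally, $L$ is
contractible, so (G1) applies.
\end{proof}

Let $(f,c)$ be a truncated generating family for $L$. For $x\in\partial D$, the
pair $(f_x,c(x))$ lies in $\cM^-$. The sets $\{f_x\leq c(x)\}$ vary by isotopy,
so they are tubes for all $x\in D$. We obtain a map of pairs
\[
\kappa(f,c):(D,\partial D)\longrightarrow(\cT,\cM^-),
\]
where $\cM^-\to\cT$ is turned into an inclusion by a mapping cylinder. By
Proposition~\ref{prop:unique}, the homotopy class of this map does not depend
on $(f,c)$. We denote it by $\kappa(L)$.

\subsection{Computation}

\begin{prop}\label{prop:nonzero}
The class $\kappa(L)$ is represented by the image of $\pm h\circ\sigma$ in
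$\pi_n(\cT,BO)$. In particular, it is nontrivial.
\end{prop}

\begin{proof}
We first convert $G$ into a truncated generating family. Replacing $u$ by
$\lambda u$ in \eqref{eq:G}, with $\lambda\in[0,1]$, gives functions
$G^\lambda$. They satisfy $G^1=G$ and $G^0(\xi,b,w)=\tilde q_b(w)$, and they
all equal $Q$ outside $U$. Choose $S$ so that their fiberwise critical values
lie in $(-S/4,S/4)$.

Choose a smooth family of functions $P_s:\rr\to\rr$, $s\in[-1,1]$, such that:
\begin{itemize}
\item $P_s(t)=t$ when $s=-1$ or $|t|$ is large;
\item $P_s$ has no critical points for $s<0$, and has a birth at $s=0$;
\item for $s>0$, $P_s$ has just two critical points, a local maximum and a
local minimum with values $S/2\pm\rho(s)$, where $\rho$ increases from $0$ to
$S/2$.
\end{itemize}
Let $\alpha(|w|)$ equal $1$ on a ball outside which
$|\nabla_wG^\lambda|\geq1$, and let it then decrease slowly to $-1$. Set
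\[
g^\lambda(x,w,t)=G^\lambda(x,w)+P_{\alpha(|w|)}(t).
\]
In the fiber coordinates $(w,\,t+G^\lambda(x,w))$, this function is
linear-at-infinity. Because $\alpha$ varies slowly, all of its fiber critical
points lie where $\alpha=1$. So $S/2$ is a regular value for every $x$ and
$\lambda$, and $(g^1,S/2)$ is a truncated generating family for $L$.

The homotopy in $\lambda$ is constant outside $U$, and $g^0$ depends on $x$
only through $b$. Therefore $\kappa(L)$ is represented by the composite of
$\sigma$ with the family of tubes
\[
T_b=\{(w,t):\tilde q_b(w)+P_{\alpha(|w|)}(t)\leq S/2\},
\qquad b\in I^k/\partial I^k.
\]

To identify $T_b$, intersect it with the lines on which $w$ is constant. Each
intersection is a half-line, together with a bounded interval when
$\alpha(|w|)>0$ and $-\rho<\tilde q_b(w)\leq\rho$. Here $\rho$ stands for
$\rho(\alpha(|w|))$. The interval is born where $\tilde q_b=\rho$ and merges
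with the half-line where $\tilde q_b=-\rho$.

By homogeneity, the set $\{\alpha\geq0,\ |\tilde q_b|\leq\rho\}$ is a
star-shaped ball. Radial projection identifies the part of its boundary where
merging occurs with $R_b$. Thus, after an isotopy that depends continuously on
$b$ and after rounding corners,
\[
T_b=\bigl(\rr^N\times(-\infty,0]\bigr)\ \cup\
\bigl(\widehat R_b\times[0,1]\bigr)\ \cup\ \bigl(D^N\times[1,2]\bigr),
\]
where $\widehat R_b\cong R_b\times I$ is a radial collar of $R_b$ in $D^N$. One
may picture a floor and a roof, joined by a wall that stands on $R_b$.

For $R_b=R_Q$, this is the standard tube. Adding $H_b$ to $R_Q$ adds
$H_b\times I\times[0,1]$ to the wall. This piece is attached along the old
wall, the floor and the roof. It is therefore the stabilization of $H_b$ by the
product with $I$ and then with $(I,\partial I)$. So the family $T_b$ represents
the image of $\pm h$ in $\pi_k\cT$, which proves the first assertion.

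The class $h\circ\sigma$ is nonzero and has $p$-power order, while $\pi_n(G/O)$
has order prime to $p$. The second assertion now follows from
Theorem~\ref{thm:waldhausen}.
\end{proof}

\section{Applications to Generating Families and Fillings}
\label{sec:applications}

\subsection{Generating Families}

A linear-at-infinity generating family over $\rr^n$ extends over
$S^n=\rr^n\cup\{\infty\}$. So Theorem~\ref{thm:main}(3) follows from the next
statement.

\begin{prop}\label{prop:nogf}
Regarded as a Legendrian in $J^1S^n$, the sphere $\Lambda$ has no
linear-at-infinity generating family.
\end{prop}

\begin{proof}
Suppose that $f$ is one. Truncating between the two sheets of the saucer gives
a truncated generating family for $L$ over $D$. We show that its tube invariant
is trivial, which contradicts Proposition~\ref{prop:nonzero}.

The first step is to open up the cusp edge. For $x\notin E$, the function $f_x$
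is a submersion. Over $\partial E$, it has a single birth-death point. We apply
the uniqueness of births \cite{Ce,Ig}. After a homotopy near $\partial E$, the
family there is obtained from a family of submersions $\bar f_x$, equal to
$f_x$ further out, by inserting a small standard cancelling pair. The pair is
specified by a point $\eta(x)\in\rr^m$ and a subspace
$V(x)\subset\ker d\bar f_x|_{\eta(x)}$ of negative directions.

Let $B\supset E$ be the complement of a small open disk about $\infty$. We may
assume that $\bar f_x=f_\infty$ along $\partial B$. The data $(\eta,V)$ form a
section of a fiber bundle over $\partial E$, so they extend over the annulus
$B\setminus\operatorname{Int}E$. Since $\rr^m$ is contractible, we may arrange
that $\eta$ is a constant $\eta_0$ along $\partial B$.

Insert the cancelling pair over the whole annulus. We obtain a family $f'$ over
the ball $B$, equal to $f$ over $D$, and regular values $c(x)$ with the
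following properties:
\begin{enumerate}
\item $(f'_x,c(x))\in\cM^-$ for all $x\in B\setminus\operatorname{Int}D$;
\item $(f'_x,c(x))\in\cM^+$ for all $x\in B$;
\item for $x\in\partial B$, we have $(f'_x,c(x))=F(V(x))$. Here $F(V)$ denotes
$f_\infty$ with the standard pair inserted at $(\eta_0,V)$, truncated between
the two critical values.
\end{enumerate}
By (1), the sublevel sets of $f'$ over $(B,\partial B)$ represent $\kappa(L)$.
By (2) and (3), this representative factors as
\[
(B,\partial B)\longrightarrow(\cM^+,BO)\longrightarrow(\cT,\cM^-),
\]
where $BO$ maps to both $\cM^+$ and $\cM^-$ by $F$. The negative eigenspace at
the upper critical point of $F(V)$ is $V\oplus\rr$. So $F:BO\to\cM^+$ is a weak
equivalence, by Lemma~\ref{lem:morse}. Hence $\pi_n(\cM^+,BO)=0$, and
$\kappa(L)$ is trivial.
\end{proof}

\subsection{Fillings}

The finite order of $\Lambda$ controls the topology of any filling.

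\begin{proof}[Proof of Theorem~\ref{thm:main}(4)]
Suppose that $W$ is an exact Lagrangian filling of $\Lambda$. It is connected,
since there are no closed exact Lagrangians in $\mathbb C^{n+1}$. Take $r$
disjoint translates of $W$ and attach $r-1$ Lagrangian $1$-handles
\cite[Corollary 4.6]{BST}. Then append the concordance induced by the isotopy
in Theorem~\ref{thm:main}(1). The result is an exact filling $W'$ of the
standard unknot that is homotopy equivalent to a wedge of $r$ copies of $W$.

Attaching a Weinstein handle to the ball along the unknot gives $T^*S^{n+1}$.
The union of $W'$ with the core of the handle is a closed exact Lagrangian
there. By the theorem of Abouzaid and Kragh \cite{Ab,Kr1}, it is a homotopy
sphere. Hence $W'$ is contractible, and so is its homotopy retract $W$.

The stable Gauss map of $W$ is therefore null-homotopic. By (G3),
$\Lambda\subset J^1S^n$ has a linear-at-infinity generating family. This
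contradicts Proposition~\ref{prop:nogf}.
\end{proof}

\appendix
\section{Proof of Proposition~\ref{prop:input}}\label{sec:input}

Put $e=2p-2$, so that $k=2e+1$, $j=pe-2$ and $n=(p+2)e-1$. We use Toda's
calculations \cite{To}. In degrees $0<i<2pe-4$, the $p$-primary part of
$\pi^s_i$ consists of:
\begin{itemize}
\item the image of $J$, in degrees $i\equiv-1\pmod e$, beginning with
$\alpha_1$ in degree $e-1$;
\item a group $\zz/p$ generated by $\beta_1$, in degree $j$;
\item a group $\zz/p$ generated by $\alpha_1\beta_1$, in degree $j+e-1$.
\end{itemize}
Moreover, $\beta_1$ desuspends to $S^{2p-1}$.

It follows that $\pi_k^s$ has no $p$-torsion. Since $n\equiv3\pmod4$, we have
$\pi_{n-1}O=0$. Thus $\pi_n(G/O)$ is the cokernel of $J$ in degree $n$, which
is finite and has no $p$-torsion. This proves part (1).

For part (2), note that $\cH$ is an infinite loop space, so $h\circ\sigma$ is
the product of $h$ with the stable class of $\sigma$. It therefore suffices to
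prove the following two lemmas.

\begin{lem}\label{lem:X}
For large $p$, there is a closed framed submanifold $X^j\subset\rr^{n-1}$ that
fibers over $S^{N-1}$ and whose framed bordism class is a nonzero multiple of
$\beta_1$.
\end{lem}

\begin{proof}
Let $G_{k-1}$ be the space of self-equivalences of $S^{k-2}$. Since
$k-2\geq2p-1$, the class $\beta_1$ lifts to an element of $p$-power order in
$\pi_{j+k-2}(S^{k-2})$, and hence to one in $\pi_j(G_{k-1})$.

By Levine's exact sequence for framed knots \cite{Le}, an element of
$\pi_j(G_{k-1})$ with zero surgery obstruction is represented by a framed
homotopy $j$-sphere in $\rr^{j+k-1}=\rr^{n-1}$. The obstruction group has no
odd torsion. We obtain a framed homotopy sphere $\Sigma\subset\rr^{n-1}$ that
represents $\pm\beta_1$.

Let $d=j-N+1$, and consider the Gromoll map
\[
\pi_{N-2}\mathrm{Diff}_\partial(D^d)\longrightarrow
\pi_{N-2}\widetilde{\mathrm{Diff}}_\partial(D^d)\cong\Theta_j.
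\]
The number $d$ grows quadratically in $p$, while $N$ grows linearly. So for
large $p$, the degree $N-2$ lies well inside the concordance stable range of
$D^d$ \cite{Ig}. In that range, the map from diffeomorphisms to block
diffeomorphisms is surjective on homotopy groups after inverting $2$, by
Burghelea and Lashof \cite{BL}. After replacing $\Sigma$ by a connected sum of
$2^i$ copies of itself for some $i$, we may assume that it is the image of a
class $\phi$ under the Gromoll map.

Use $\phi$, acting on a hemisphere, as the clutching function of an
$S^d$-bundle over $S^{N-1}$. Up to orientation, the total space is
$X=(S^d\times S^{N-1})\,\#\,\Sigma$. Embed $S^d\times S^{N-1}$ as a
hypersurface in $\rr^{j+1}\subset\rr^{n-1}$ with its null-bordant framing, and
form the framed connected sum with $\Sigma$. This embeds $X$ with the required
bordism class.
\end{proof}

\begin{lem}\label{lem:product}
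For $p\geq5$, there is a class $h\in\pi_k\cH=\pi_{k+1}\Wh$ of $p$-power order
with $\beta_1h\neq0$.
\end{lem}

The class $h$ is the one in degree $4p-2$ in Rognes's calculation at regular
primes \cite{Ro}. We give an argument that does not need regularity.

\begin{proof}
All spectra in this proof are completed at $p$. The suspension spectrum of
$\CP^\infty$ has a summand $Y$ with one cell in each dimension $2+ie$, for
$i\geq0$ \cite{MNT}. Let $Z=\Sigma^{-2p}(Y/S^2)$, which has cells in dimensions
$0,e,2e,\dots$. If $y$ generates $H^2(\CP^\infty;\zz/p)$, then
$P^1(y^p)=p\,y^{2p-1}=0$. Since $P^1$ detects $\alpha_1$, the $e$-cell of $Z$
is attached trivially.

We claim that $\alpha_1\beta_1$ remains nonzero on the bottom cell of $Z$. The
kernel of $\pi_{j+e-1}S^0\to\pi_{j+e-1}Z$ is the image of $\pi_{j+e}(Z/S^0)$.
The $ie$-cell contributes $\pi^s_{j+e-ie}$ to the latter group, and by Toda's
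list this vanishes for $i\geq2$. So the group is generated by $\beta_1$ on the
$e$-cell. Its boundary is zero because that cell is attached trivially, which
proves the claim.

The class $\alpha_1$ on the bottom cell is an element of $\pi_k(Y/S^2)$. It
lifts to $\pi_kY$ because $\pi^s_{2e-2}=0$. It then lifts along the collapse
map $\CP^\infty_{-1}\to\Sigma^\infty\CP^\infty_+$, whose fiber is $S^{-2}$,
because $\pi^s_{2e+2}=0$. By the claim, the resulting class
$\bar h\in\pi_k\CP^\infty_{-1}$ satisfies $\beta_1\bar h\neq0$.

By Dundas's theorem \cite{Du}, the square of cyclotomic traces
\[
\begin{CD}
K(\sph) @>>> K(\zz)\\
@VVV @VVV\\
TC(\sph) @>>> TC(\zz)
\end{CD}
\]
is homotopy cartesian. We have $TC(\sph)\simeq\sph\vee\Sigma\CP^\infty_{-1}$
\cite{BHM}. For $i>0$, the group $\pi_{2i}TC(\zz)$ vanishes unless $p-1$
divides $i$ \cite{BM}. Since $k+1=2(2p-1)$, it follows that
$\pi_{k+1}TC(\zz)=0$. Hence $\bar h$ is the trace of a class
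$h\in\pi_{k+1}K(\sph)$, and $\beta_1h\neq0$.

Finally, $\pi^s_{k+1}$ has no $p$-torsion, so $h$ lies in $\pi_{k+1}\Wh$.
Before completion, the homotopy groups of $\Wh$ are finitely generated, and
they are finite in even degrees; see \cite{Ro}. Thus $h$ is an element of
$p$-power order in the uncompleted group.
\end{proof}

\begin{thebibliography}{ACGK}

\bibitem[Ab]{Ab} M.~Abouzaid, \emph{Nearby Lagrangians with vanishing Maslov
class}, Invent. Math. \textbf{189} (2012).

\bibitem[ACGK]{ACGK} M.~Abouzaid, S.~Courte, S.~Guillermou and T.~Kragh,
\emph{Twisted generating functions and the nearby Lagrangian conjecture},
arXiv:2011.13178.

\bibitem[AGI]{AGI} D.~\'Alvarez-Gavela and K.~Igusa, \emph{A Legendrian Turaev
torsion via generating families}, arXiv:1911.01393.

\bibitem[AGIS]{AGIS} D.~\'Alvarez-Gavela, K.~Igusa and M.~Sullivan,
\emph{Legendrian and Lagrangian higher torsion}, arXiv:2603.28007.

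\bibitem[BHM]{BHM} M.~B\"okstedt, W.-C.~Hsiang and I.~Madsen, \emph{The
cyclotomic trace and algebraic $K$-theory of spaces}, Invent. Math.
\textbf{111} (1993).

\bibitem[BM]{BM} M.~B\"okstedt and I.~Madsen, \emph{Topological cyclic homology
of the integers}, Ast\'erisque \textbf{226} (1994).

\bibitem[BST]{BST} F.~Bourgeois, J.~Sabloff and L.~Traynor, \emph{Lagrangian
cobordisms via generating families: constructions and geography},
arXiv:1409.3152.

\bibitem[BL]{BL} D.~Burghelea and R.~Lashof, \emph{Geometric transfer and the
homotopy type of the automorphism groups of a manifold}, Trans. Amer. Math.
Soc. \textbf{269} (1982).

\bibitem[Ce]{Ce} J.~Cerf, \emph{La stratification naturelle des espaces de
fonctions diff\'erentiables r\'eelles et le th\'eor\`eme de la
pseudo-isotopie}, Publ. Math. IH\'ES \textbf{39} (1970).

\bibitem[Ch]{Ch} Yu.~Chekanov, \emph{Critical points of quasi-functions and
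generating families of Legendrian manifolds}, Funct. Anal. Appl. \textbf{30}
(1996).

\bibitem[CS]{CS} S.~Courte and V.~Shende, \emph{A topological classification of
generating functions}, arXiv:2606.00687.

\bibitem[Du]{Du} B.~Dundas, \emph{Relative $K$-theory and topological cyclic
homology}, Acta Math. \textbf{179} (1997).

\bibitem[EG]{EG} Ya.~Eliashberg and M.~Gromov, \emph{Lagrangian intersection
theory: finite-dimensional approach}, Amer. Math. Soc. Transl. Ser. 2
\textbf{186} (1998).

\bibitem[GPS]{GPS} S.~Ganatra, J.~Pardon and V.~Shende, \emph{Microlocal Morse
theory of wrapped Fukaya categories}, arXiv:1809.08807.

\bibitem[GKS]{GKS} S.~Guillermou, M.~Kashiwara and P.~Schapira, \emph{Sheaf
quantization of Hamiltonian isotopies and applications to nondisplaceability
problems}, Duke Math. J. \textbf{161} (2012).

\bibitem[HS]{HS} K.~Hayden and J.~Sabloff, \emph{Positive knots and Lagrangian
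fillability}, arXiv:1307.7683.

\bibitem[Ig]{Ig} K.~Igusa, \emph{The stability theorem for smooth
pseudoisotopies}, $K$-Theory \textbf{2} (1988).

\bibitem[Kr1]{Kr1} T.~Kragh, \emph{Parametrized ring-spectra and the nearby
Lagrangian conjecture}, with an appendix by M.~Abouzaid, Geom. Topol.
\textbf{17} (2013).

\bibitem[Kr2]{Kr2} T.~Kragh, \emph{Generating functions in $\rr^{2n}$ and the
Hatcher--Waldhausen map}, arXiv:1804.02557.

\bibitem[KL]{KL} C.~Kuo and W.~Li, \emph{Spherical adjunction and Serre functor
from microlocalization}, arXiv:2210.06643.

\bibitem[La]{La} F.~Latour, \emph{Transversales lagrangiennes, p\'eriodicit\'e
de Bott et formes g\'en\'eratrices pour une immersion lagrangienne dans un
cotangent}, Ann. Sci. \'Ecole Norm. Sup. \textbf{24} (1991).

\bibitem[Le]{Le} J.~Levine, \emph{A classification of differentiable knots},
Ann. of Math. \textbf{82} (1965).

\bibitem[Li]{Li} W.~Li, \emph{Existence of generating families on Lagrangian
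cobordisms}, arXiv:2308.05727.

\bibitem[MNT]{MNT} M.~Mimura, G.~Nishida and H.~Toda, \emph{Localization of
CW-complexes and its applications}, J. Math. Soc. Japan \textbf{23} (1971).

\bibitem[OAI]{OAI} OpenAI, \emph{A counterexample to the nearby Lagrangian
conjecture}, preprint, September 2026, \texttt{github.com/openai/math}.

\bibitem[Ro]{Ro} J.~Rognes, \emph{The smooth Whitehead spectrum of a point at
odd regular primes}, Geom. Topol. \textbf{7} (2003), 155--184.

\bibitem[ST]{ST} J.~Sabloff and L.~Traynor, \emph{Obstructions to Lagrangian
cobordisms between Legendrians via generating families}, arXiv:1109.5660.

\bibitem[To]{To} H.~Toda, \emph{On iterated suspensions I, II, III}, J. Math.
Kyoto Univ. \textbf{5} (1965--66) and \textbf{8} (1968).

\bibitem[Wa]{Wa} F.~Waldhausen, \emph{Algebraic $K$-theory of spaces, a
manifold approach}, Current Trends in Algebraic Topology, CMS Conf. Proc.
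\textbf{2} (1982).

\bibitem[WJR]{WJR} F.~Waldhausen, B.~Jahren and J.~Rognes, \emph{Spaces of PL
manifolds and categories of simple maps}, Ann. of Math. Studies \textbf{186}
(2013).

\end{thebibliography}

\end{document}
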